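\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\quad}

\begin{document}

\title{Collapsed aspherical manifolds of dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed $4$-manifold is a graph-manifold if it can be cut along
$\pi_1$-injective flat, nil or sol hypersurfaces into aspherical pieces which
are Seifert fibred by tori. We prove that every closed orientable aspherical
$4$-manifold with an $F$-structure is homotopy equivalent to a graph-manifold.
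This determines the homotopy types of the orientable aspherical $4$-manifolds
that collapse with bounded curvature. For collapse with only a lower Ricci
curvature bound, we prove the corresponding decomposition of the fundamental
group. No bound on the diameter is assumed.
\end{abstract}

\maketitle

\section*{Introduction}

Waldhausen's graph-manifolds \cite{Wa} are the $3$-manifolds assembled from
Seifert pieces along tori. The tori are allowed to be compressible, but in an
aspherical manifold they can be replaced by incompressible ones. The same
manifolds appear in Riemannian geometry as those which collapse, either with
bounded curvature \cite{CG1,CG2} or with curvature bounded below \cite{SY}.
A closed aspherical $3$-manifold which collapses with Ricci curvature bounded
below has zero simplicial volume \cite{Gr}, so by geometrization it is again a
graph-manifold.

In dimension $4$, Mozgova \cite{Mo} introduced graph-manifolds whose blocks are
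$T^2$-bundles over surfaces. She proved that a homotopy equivalence between two
of them, with reduced structures, is homotopic to a diffeomorphism. Her blocks
are $\pi_1$-injective from the outset, and a collapsed manifold does not come in
this form. With bounded curvature it carries an $F$-structure, a system of local
torus actions \cite{CG2,Ro}, but the orbits may be compressible. With a Ricci
bound the local actions are no longer available, and there is no geometrization
theorem to take their place. Structure theorems for collapsed aspherical
manifolds are known when both curvature and diameter are bounded \cite{Fu}, and
when the curvature is nonpositive \cite{CCR}. For global circle actions on
$4$-manifolds see \cite{Ch}, and for lower curvature bounds see \cite{Ya}.
Under a Ricci bound alone, the known conclusions are numerical: the simplicial
volume and the $L^2$-Betti numbers vanish \cite{Gr,Sa}.

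We show that in dimension $4$ asphericity is enough to force a
graph-structure. We write VPC for virtually polycyclic, and call the Hirsch
length of a VPC group its \emph{rank}.

\head{Definition} 1) A \emph{block} is a compact $4$-manifold
$(\R^k\times Y)/G$, where $1\le k\le4$ and $Y$ is a contractible manifold. The
group $G$ acts freely and properly, permutes the fibres $\R^k$ by affine maps,
and contains the lattice $\Z^k$ of fibre translations as a normal subgroup. The
boundary components are required to be aspherical and $\pi_1$-injective, with
VPC fundamental groups.

2) A \emph{graph-manifold} is a closed $4$-manifold obtained by gluing blocks
along diffeomorphisms of boundary components.

\medskip
Thus a block is Seifert fibred by $k$-tori over an aspherical
$(4-k)$-orbifold. The blocks of \cite{Mo} have $k=2$ and no singular fibres.

\head{Definition} A \emph{graph-structure} on a group is a decomposition as a
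finite graph of groups, possibly a single vertex, in which each edge group is
VPC of rank $3$ and each vertex group has a normal subgroup $\Z^k$ with
$k\ge1$.

\head{Main theorem} {\sl There is a constant $\varepsilon>0$ such that the
following holds for every closed orientable aspherical smooth $4$-manifold $M$.

{\rm 1)} If $M$ has a metric with $\Ric\ge-3$ in which every unit ball has
volume less than $\varepsilon$, then $\pi_1(M)$ has a graph-structure.

{\rm 2)} If $M$ has a metric with $|\sec|\le1$ in which every unit ball has
volume less than $\varepsilon$, or more generally if $M$ has an $F$-structure,
then $M$ is homotopy equivalent to a graph-manifold.}

\medskip
Conversely, every graph-manifold is homotopy equivalent to a manifold of zero
minimal volume, so the list of homotopy types in 2) is exact. Part 1) comes from
a topological statement about open covers of multiplicity $4$. Such covers are
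studied in \cite{CLM}, and for geometric $4$-manifolds in \cite{CCN}.

The theorem has two limitations. In 1) we do not prove that the quotient of a
vertex group by a normal $\Z$ is a $3$-orbifold group; see Remark~\ref{wall}.
In 2) we do not obtain a homeomorphism. For aspherical $4$-manifolds in general,
the homotopy type determines neither the smooth type \cite{DHHRS} nor, according
to the preprint \cite{OAI}, the topological type.

Section~1 contains the main technical result, a decomposition of the equivariant
homology of a $3$-complex with cyclic stabilizers. Sorting stabilizers by
commensurability is an idea of L\"uck and Weiermann \cite{LW}. We refine it one
prime at a time, in the spirit of Newman's theorem on periodic maps, and this is
what produces normal subgroups rather than commensurated ones. Section~2 recalls
the torus decomposition of a Poincar\'e duality group and studies subgroups of
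rank $2$ in an atoroidal piece. Section~3 proves the main theorem.

\section{3-dimensional complexes with cyclic stabilizers}

When a group $\pi$ acts on a simplicial complex, we assume that the stabilizer
$\pi_\sigma$ of a simplex $\sigma$ fixes it pointwise. We write $H^\pi_*$ for
the homology of the Borel construction. If $U$ is a $\pi$-set, $H_*(\pi,U)$
denotes the equivariant homology of the cone on $U$ relative to $U$. Thus there
is an exact sequence
\[
\dots\to\bigoplus_{u\in\pi\backslash U}H_j(\pi_u)\to H_j(\pi)\to H_j(\pi,U)
\to\bigoplus_{u\in\pi\backslash U}H_{j-1}(\pi_u)\to\cdots
\]
If $Z'\subset Z$ is an invariant subcomplex, an equivariant map $Z'\to U$ induces
a map $H^\pi_*(Z,Z')\to H_*(\pi,U)$. It is natural with respect to subgroups of
$\pi$.

\head{Commensurators} The commensurator $\Comm(B)$ of a subgroup $B$ consists of
the elements $g$ for which $B\cap gBg^{-1}$ has finite index in both $B$ and
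$gBg^{-1}$. Let $C=\langle c\rangle$ be infinite cyclic. For $g\in\Comm(C)$ we
have $gc^mg^{-1}=c^n$ with $m,n\ne0$, and $\Delta(g)=n/m$ defines the
\emph{modular homomorphism} $\Delta:\Comm(C)\to\Q^*$. It depends only on the
commensurability class of $C$.

Let $p$ be a prime. Two infinite cyclic subgroups are \emph{$p$-commensurable}
if their intersection has finite index prime to $p$ in each of them. This is an
equivalence relation. Denote by $\Comm_p(C)$ the stabilizer of the class of $C$
under conjugation. The $p$-adic valuation of $\Delta$ vanishes on $\Comm_p(C)$.

\head{Main technical result} For a $\pi$-complex $Z$, let $Z_2$ be the
subcomplex of simplices whose stabilizer is not cyclic. The trivial group counts
as cyclic.

\begin{prop}\label{tech}
Let a torsion-free group $\pi$ act on a simplicial complex $Z$ of dimension at
most $3$, and let $p$ be a prime. Then $H_4^\pi(Z,Z_2;\F_p)$ is spanned by the
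images of the groups $H_4^H(Z,Z_2;\F_p)$, where $H=\Comm_p(C)$ and $C$ runs over
the infinite cyclic subgroups of $\pi$.
\end{prop}

\begin{proof}
\head{Step 1} \textsl{A description of $H_4$.}
For a subgroup $H\subset\pi$, the equivariant spectral sequence of $(Z,Z_2)$ has
\[
E^1_{ij}=\bigoplus_\sigma H_j(H\cap\pi_\sigma;\F_p),
\]
where $\sigma$ runs over the $H$-orbits of $i$-simplices not in $Z_2$
\cite[VII.7]{Br}. These groups vanish for $i\ge4$ and for $j\ge2$. Put
$E_i(H)=E^1_{i1}$. Then, naturally in $H$,
\[
H_4^H(Z,Z_2;\F_p)=\ker\bigl(d:E_3(H)\to E_2(H)\bigr).
\]
The differential $d$ is the signed sum of the maps induced by including the
stabilizer of a simplex in the stabilizers of its faces.

\head{Step 2} \textsl{Splitting the complex.}
Let $\kappa$ be a $p$-commensurability class and $H$ its stabilizer. Every member
of $\kappa$ lies in $H$. Let $E_i^\kappa\subset E_i(H)$ be the sum of the terms
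with $\pi_\sigma\in\kappa$.

Suppose that $\pi_\sigma\in\kappa$, and that $\tau$ is a face of $\sigma$ not in
$Z_2$. Then $\pi_\tau$ is a cyclic group containing $\pi_\sigma$. It centralizes
$\pi_\sigma$, so it lies in $H$. The map
$H_1(\pi_\sigma;\F_p)\to H_1(\pi_\tau;\F_p)$ is multiplication by the index, up
to sign, so it is zero unless $\pi_\tau\in\kappa$. Hence $E_*^\kappa$ is a
subcomplex of $E_*(H)$.

Two simplices with stabilizers in $\kappa$ lie in the same $\pi$-orbit if and
only if they lie in the same $H$-orbit. Simplices with trivial stabilizer
contribute nothing to $E_*$. Therefore the natural map
$\bigoplus_\kappa E_*^\kappa\to E_*(\pi)$ is an isomorphism of complexes, where
we take one $\kappa$ from each conjugacy class. Every cycle in $E_3(\pi)$ is thus
a sum of images of cycles in the complexes $E_*^\kappa$, and Step~1 completes the
proof.
\end{proof}

\section{Polycyclic subgroups}

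From now on $M$ is a closed orientable aspherical smooth $4$-manifold, $X$ is its
universal cover, and $\pi=\pi_1(M)$. The group $\pi$ is torsion-free, and its
subgroups of infinite index have cohomological dimension at most $3$. In this
section we assume that $\pi$ is not VPC, so its VPC subgroups have rank at most
$3$. A group \emph{virtually fixes} a point if a subgroup of finite index fixes
it.

We use the following results.

\begin{enumerate}
\item[(A)] If a finitely generated group with $\cd\le3$ has a normal subgroup
$\Z^2$, then the quotient is virtually free, possibly finite \cite[\S8]{Bi}.

\item[(B)] A virtually solvable $PD_n$ group is VPC of rank $n$ \cite{Bi}. A
torsion-free solvable group has $\cd$ at least its Hirsch length. If the two are
finite and equal, it is a duality group of type FP \cite{Kr1}.

\item[(C)] A subgroup of $\pi$ which is a $3$-dimensional duality group of type
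FP contains a $PD_3$ subgroup \cite{KK}.

\item[(D)] The group $\pi$ acts minimally, with finite quotient, on a tree $T$,
possibly a point, whose edge stabilizers are VPC of rank $3$. Each vertex
stabilizer $G_v$ either has a normal VPC subgroup of rank at least $2$, or is
\emph{atoroidal}: every VPC subgroup of rank $3$ of $G_v$ virtually fixes an edge
at $v$.
\end{enumerate}

Statement (D) is the torus decomposition. Kropholler \cite{Kr2} proved it under a
chain condition on centralizers. For the general case see \cite{DS} and
\cite[Theorem~12.3]{SS}; the commensurator vertices allowed in \cite{SS} are VPC
here, by \cite{KR}.

Let $\partial G_v$ be the set of edges at $v$. By \cite{BE},
$(G_v,\partial G_v)$ is an orientable $PD_4$ pair, and $[M]$ maps to its
fundamental class. In particular $G_v$ is finitely generated. For
$H\subset G_v$, duality gives
\begin{equation}\label{dual}
H_4(H,\partial G_v;\F_p)\cong H^0(G_v;\F_p[G_v/H])=
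\begin{cases}\F_p&\text{if }[G_v:H]<\infty,\\0&\text{otherwise.}\end{cases}
\end{equation}

An infinite VPC subgroup $B\subset\pi$ either fixes a vertex of $T$, or preserves
a unique line, its \emph{axis}, on which some element acts by translation. In the
first case let $T(B)$ be the subtree of points virtually fixed by $B$. In the
second case let $T(B)$ be the axis. In both cases $T(B)$ depends only on the
commensurability class of $B$. The stabilizer of a line in $T$ is VPC, since it
maps to the infinite dihedral group with kernel in an edge group.

Call a vertex $v$ \emph{bad} if $G_v$ has no normal subgroup $\Z^k$ with $k\ge1$.
Every infinite VPC group has a characteristic subgroup $\Z^k$ with $k\ge1$.
Hence the stabilizer of a bad vertex is atoroidal and is not VPC. For the rest of
this section $v$ is a bad vertex and $G=G_v$.

\begin{lemma}\label{oneedge}
A subgroup $A\cong\Z^2$ of $G$ virtually fixes at most one edge at $v$.
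\end{lemma}

\begin{proof}
For $H\subset G$, let $n(H)$ be the number of $H$-orbits of edges at $v$ whose
stabilizer in $H$ has rank $3$. The exact sequence of $(H,\partial G)$ and
\eqref{dual} give
\begin{equation}\label{count}
n(H)\le\dim H_3(H;\F_2)+1,
\end{equation}
and the term $1$ can be dropped if $H$ has infinite index in $G$.

Suppose that $A$ virtually fixes two edges at $v$, with stabilizers $S$ and $S'$.

\head{Case 1} $S\cap S'$ has rank $3$.

The group $H=S\cap S'$ has infinite index in $G$, since $G$ is not VPC. But
$n(H)\ge2$ and $H_3(H;\F_2)=\F_2$, which contradicts \eqref{count}.

\head{Case 2} $S\cap S'$ has rank $2$.

Each of $S$ and $S'$ is virtually a lattice in $\R^3$, Nil or Sol. In such a
lattice, every subgroup $\Z^2$ has a normalizer of finite index. So we may
replace $A$ by a subgroup of finite index in $A\cap S\cap S'$, and find
$s\in S$, $s'\in S'$ which normalize $A$ and have infinite order modulo $A$.

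Put $N=\langle A,s,s'\rangle$. Since $T$ has an edge, $G$ has infinite index in
$\pi$, so $\cd N\le3$. By (A), $N/A$ is virtually free. It is not virtually
cyclic, because $s$ and $s'$ have no common nontrivial power modulo $A$. Hence
$N/A$ contains infinitely many infinite cyclic subgroups, no two of which have
commensurable conjugates. Their preimages in $N$ are VPC of rank $3$, so each
virtually fixes an edge at $v$. These edges lie in different $N$-orbits. Thus
$n(N)$ is infinite, while $H_3(N;\F_2)$ is finite-dimensional. This contradicts
\eqref{count}.
\end{proof}

\begin{lemma}\label{noedge}
Suppose that a subgroup $A\cong\Z^2$ of $G$ virtually fixes no edge at $v$. Then
every finitely generated subgroup of $\Comm(A)$ is VPC of rank at most $2$.
\end{lemma}

\begin{proof}
We have $T(A)=\{v\}$, so $\Comm(A)\subset G$. Since $G$ is atoroidal,

\smallskip
\noindent$(*)$\quad no VPC subgroup of rank $3$ of $G$ meets $A$ in a subgroup of
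finite index in $A$.
\smallskip

\noindent
Conjugation defines $\rho:\Comm(A)\to GL(A\otimes\Q)$. Let $K$ be its kernel.

Let $K_0\subset K$ be finitely generated and contain $A$. It centralizes a
subgroup $A'$ of finite index in $A$. By $(*)$, $K_0/A'$ is a torsion group.
Suppose that $K_0$ had finite index in $G$. Its normal core would contain a
central $\Z^2$, and the finitely many $G$-conjugates of that subgroup would
generate a normal subgroup $\Z^k$ of $G$. As $v$ is bad, this is impossible. So
$\cd K_0\le3$, and $K_0/A'$ is finite by (A). A torsion-free group whose centre
has finite index is abelian. It follows that $K$ is abelian of rank $2$.

Suppose that $\rho(g)$ has infinite order for some $g\in\Comm(A)$. Then
$L=\langle A,g\rangle$ is metabelian of Hirsch length $3$. By (B) it has infinite
index in $\pi$, so $\cd L=3$ and $L$ is a duality group of type FP. By (C), $L$
contains a $PD_3$ subgroup, and by (B) this subgroup is VPC of rank $3$. Its
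intersection with $K$ has rank $2$ and is therefore commensurable with $A$. This
contradicts $(*)$.

So the image of $\rho$ is a torsion group. Finitely generated torsion subgroups
of $GL_2(\Q)$ are finite. Hence every finitely generated subgroup of $\Comm(A)$
has a subgroup of finite index in $K$.
\end{proof}

The next proposition says that the noncyclic VPC subgroups cannot carry the
fundamental class of a bad vertex.

\begin{prop}\label{setU}
There is a $\pi$-set $U$ with the following properties, for every prime $p$.
\begin{enumerate}
\item[(i)] For every $\pi$-complex $Z$ with VPC stabilizers there is an
equivariant map $Z_2\to U$.
\item[(ii)] The image of $[M]$ in $H_4(\pi,U;\F_p)$ is nonzero.
\item[(iii)] If $H\subset\pi$ and $H_4(H,U;\F_p)\ne0$, then some conjugate of $H$
contains a subgroup of finite index of $G$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V$ be the orbit of $v$, and let $U_0$ be the set of components of
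$T\setminus V$. Lemmas~\ref{oneedge} and~\ref{noedge} hold at every vertex of
$V$. A torsion-free VPC group is noncyclic exactly when its rank is at least $2$.
Call such a subgroup $B\subset\pi$ \emph{thin} if $T(B)$ is a single vertex of
$V$, or if $B$ has an axis which meets $V$. Let $U_1$ be the set of
commensurability classes of thin subgroups, and put $U=U_0\sqcup U_1$.

\head{Step 1} \textsl{If $B$ is thin, then $B$ has rank $2$, and the subgroups of
$\Comm(B)$ have no homology above degree $2$.}

If $T(B)$ is a vertex of $V$, then $B$ has rank $2$ by atoroidality, and we apply
Lemma~\ref{noedge}. If $B$ has an axis meeting $V$, the pointwise stabilizer of
the axis has rank at most $1$ by Lemma~\ref{oneedge}. So the stabilizer of the
axis is VPC of rank at most $2$, and it contains $\Comm(B)$. In both cases the
finitely generated subgroups of $\Comm(B)$ are torsion-free VPC groups of rank at
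most $2$. Homology commutes with directed unions, which gives the claim.

\head{Step 2} \textsl{Proof of {\rm(i)}.}

We assign an element $u(B)\in U$ to each VPC subgroup $B$ of rank at least $2$.
If $B$ is thin, $u(B)$ is its class in $U_1$. If $B$ is not thin, then
$T(B)\setminus V$ is nonempty and connected. This is clear for an axis. For a
virtually fixed subtree it follows from Lemma~\ref{oneedge}, since $T(B)$
contains at most one edge at each vertex of $V$. Let $u(B)\in U_0$ be the
component containing $T(B)\setminus V$.

We claim that $u(B')=u(B)$ whenever $B'\subset B$ and both have rank at least
$2$. If the ranks are equal, the groups are commensurable and there is nothing
to prove. Otherwise $B$ has rank $3$, so it is not thin. If $B$ fixes a vertex,
so does $B'$, and $T(B')\supset T(B)$. If $B$ has an axis, then $B'$ either has
the same axis or virtually fixes it pointwise. In every case $B'$ is not thin and
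$T(B')\supset T(B)$, which proves the claim.

Hence $\sigma\mapsto u(\pi_\sigma)$ is constant on each component of $Z_2$, and
it is equivariant.

\head{Step 3} \textsl{Proof of {\rm(ii)} and {\rm(iii)}.}

Let $H\subset\pi$. By Step~1, $H_4^H(U_1)=H_3^H(U_1)=0$, so the natural map
$H_4(H,U_0)\to H_4(H,U)$ is an isomorphism. Form a tree $\overline T$ with vertex
set $V\sqcup U_0$, by joining each $w\in V$ to the components of $T\setminus V$
adjacent to it. The edges of $\overline T$ at $w$ correspond to those of $T$.
Since $\overline T$ is contractible, excision gives
\[
H_4(H,U)\cong H_4^H(\overline T,U_0)\cong
\bigoplus_{w\in H\backslash V}H_4(H\cap G_w,\partial G_w).
\]
For $H=\pi$ this is $H_4(G,\partial G)$, and $[M]$ maps to the fundamental class.
This proves (ii), and (iii) follows from \eqref{dual}.
\end{proof}

\section{Graph-manifolds}

We begin with the statement that underlies part 1) of the main theorem. Call an
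open set $O\subset M$ \emph{polycyclic} if the image of
$\pi_1(O,x)\to\pi_1(M,x)$ is VPC for every $x\in O$.

\begin{theorem}\label{cover}
If $M$ has a cover by polycyclic open sets in which each point lies in at most
four sets, then $\pi$ has a graph-structure.
\end{theorem}

\begin{proof}
We may assume that $\pi$ is not VPC. It is enough to show that the tree $T$ of
(D) has no bad vertex. Suppose that $v$ is bad, and put $G=G_v$.

\head{Step 1} \textsl{For each prime $p$ there is an infinite cyclic subgroup
$C_p\subset\pi$ such that $G\cap\Comm_p(C_p)$ has finite index in $G$.}

As in \cite{Gr}, let $Z$ be the nerve of the cover of $X$ by the components of
the preimages of the given sets. It has dimension at most $3$, and $\pi$ acts on
it with VPC stabilizers. A partition of unity gives an equivariant map $X\to Z$.
Take $U$ from Proposition~\ref{setU}, and use coefficients in $\F_p$. The natural
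map $H_4(\pi)\to H_4(\pi,U)$ factors as
\[
H_4(\pi)=H_4^\pi(X)\longrightarrow H_4^\pi(Z,Z_2)\longrightarrow H_4(\pi,U).
\]
By Proposition~\ref{setU}(ii), the second arrow is nonzero. By
Proposition~\ref{tech}, $H_4(\Comm_p(C),U)\ne0$ for some infinite cyclic $C$. By
Proposition~\ref{setU}(iii), a conjugate of $C$ has the required property.

\head{Step 2} \textsl{$C_p\cap G$ is nontrivial.}

The group $G_p=G\cap\Comm_p(C_p)$ preserves $T(C_p)$, and it is not VPC. So
$T(C_p)$ is not an axis. If $T(C_p)$ did not contain $v$, then $G_p$ would fix
the first edge of the path from $v$ to $T(C_p)$, and would be VPC. Hence $C_p$
virtually fixes $v$.

\head{Step 3} \textsl{Up to commensurability, at most one infinite cyclic
subgroup of $G$ is commensurated by a subgroup of finite index of $G$.}

Suppose that $\langle c\rangle$ and $\langle c'\rangle$ are not commensurable,
and that both are commensurated by a subgroup $G_0$ of finite index. After taking
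powers, $c,c'\in G_0$. Let $\Delta$ be the modular homomorphism of
$\langle c\rangle$. There is a relation $c\,c'^m c^{-1}=c'^n$ with $m,n\ne0$, and
it gives $\Delta(c')^m=\Delta(c')^n$. If $\Delta(c')\ne\pm1$, then $m=n$. But
then $c'^m$ commutes with $c$, so $\Delta(c')^m=1$, a contradiction.

Thus $\Delta(c')=\pm1$, and $c'^2$ commutes with some nontrivial power $c^l$. The
group $A=\langle c^l,c'^2\rangle\cong\Z^2$ is commensurated by $G_0$. If $A$
virtually fixes an edge at $v$, this edge is unique by Lemma~\ref{oneedge}, so
$G_0$ fixes it and is VPC. Otherwise $G_0$ is VPC by Lemma~\ref{noedge}. Both
cases are impossible.

\head{Step 4} By Steps 2 and 3, all the $C_p$ are commensurable with one subgroup
$\langle c\rangle\subset G$. By the uniqueness in Step~3, the whole of $G$
commensurates $\langle c\rangle$. Let $\Delta:G\to\Q^*$ be the modular
homomorphism. For each $p$, the $p$-adic valuation of $\Delta$ is a homomorphism
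$G\to\Z$ which vanishes on $G_p$, so it is zero. Hence
$\Delta(G)\subset\{\pm1\}$. As $G$ is finitely generated, there is $m\ge1$ such
that every generator conjugates $c^m$ to $c^{\pm m}$. Then $\langle c^m\rangle$
is normal in $G$, and $v$ is not bad.
\end{proof}

\begin{remark}\label{wall}
If $\pi=Q\times\Z$ for a $PD_3$ group $Q$, then $M$ has a cover as in
Theorem~\ref{cover}: pull back the cover of a $3$-dimensional $K(Q,1)$ by open
stars. To obtain blocks from the hypothesis of Theorem~\ref{cover}, one would
therefore have to prove that such a $Q$ is a $3$-manifold group. This is a case
of Wall's problem on $PD_3$ groups.
\end{remark}

\head{Seifert actions} Blocks are produced by the Seifert construction of Conner
and Raymond; see \cite[Chapter~7]{LR}.

\begin{lemma}\label{seifert}
Let $\Z^k$ be a normal subgroup of a group $G$, and let $Q=G/\Z^k$ act smoothly,
properly and cocompactly on a manifold $Y$. Then this action lifts to an action
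of $G$ on $\R^k\times Y$ which is affine on the fibres, and in which $\Z^k$ acts
by the standard translations. Any two such lifts are conjugate by a map
$(t,y)\mapsto(t+\varphi(y),y)$. The lifted action is proper, and it is free if
$G$ is torsion-free.
\end{lemma}

\begin{proof}
The obstructions to existence and to uniqueness lie in
$H^j(Q;C^\infty(Y,\R^k))$ for $j=2$ and $j=1$. These groups vanish, as one sees
by averaging against a compactly supported function whose $Q$-translates sum to
$1$. Properness follows from that of the actions of $\Z^k$ on $\R^k$ and of $Q$
on $Y$.
\end{proof}

By induction on the rank, every VPC group of rank $h$ acts smoothly, properly and
cocompactly on $\R^h$.

\head{$F$-structures} We use $F$-structures in the sense of \cite{CG1}. The tori
are nontrivial and act effectively, and fixed points are allowed. We need the
following from \cite[\S1]{CG1}. There is a finite open cover $\{O_\alpha\}$ of
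$M$, with a local action of a torus $T_\alpha$ on each $O_\alpha$. On each
overlap, one of the two local actions is contained in the other. After shrinking
the cover, disjoint closed invariant sets can be separated by smooth invariant
functions.

\begin{lemma}\label{cut}
A closed $4$-manifold with an $F$-structure can be cut along disjoint closed
two-sided hypersurfaces with VPC fundamental groups so that each piece either has
VPC fundamental group, or carries an effective local action of a single torus
$T^k$, with $k=1$ or $2$, which preserves its boundary.
\end{lemma}

\begin{proof}
First, a compact connected manifold with a local torus action of cohomogeneity at
most $1$ has VPC fundamental group. Indeed, the image of the group of a principal
orbit is normal and virtually abelian, and the quotient by it is cyclic or a
quotient of $\Z/2*\Z/2$.

Choose closed invariant sets $K_\alpha\subset O_\alpha$ which cover the manifold.
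Let $f_3$ be a smooth invariant function with values in $[0,1]$, equal to $1$ on
the $K_\alpha$ with $\dim T_\alpha\ge3$, and supported in the union of the
corresponding $O_\alpha$. Define $f_2$ in the same way for $\dim T_\alpha=2$.

Let $t_3\in(0,1)$ be a regular value of $f_3$. The level $\{f_3=t_3\}$ is a
finite union of $3$-dimensional orbits, and $f_2$ is constant on each of them.
Let $t_2\in(0,1)$ be a regular value of $f_2$ different from these constants.
Cut along $\{f_3=t_3\}$ and along $\{f_3<t_3,\ f_2=t_2\}$.

These hypersurfaces, and the components of $\{f_3\ge t_3\}$, have local actions
of cohomogeneity at most $1$. The set $\{f_3\le t_3,\ f_2\ge t_2\}$ is covered by
charts of dimension $2$, and the remaining set by charts of dimension $1$. Charts
of equal dimension agree on overlaps.
\end{proof}

\begin{theorem}\label{Fthm}
If $M$ has an $F$-structure, then $M$ is homotopy equivalent to a graph-manifold.
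\end{theorem}

\begin{proof}
Take the hypersurfaces of Lemma~\ref{cut}. Each component $\widetilde\Sigma$ of
their preimage separates $X$. Its stabilizer $A$ is the image of $\pi_1(\Sigma)$
in $\pi$, where $\Sigma$ is the corresponding hypersurface of $M$.

\head{Step 1} \textsl{Separating off the compressible hypersurfaces.}

If $A$ has rank $3$, then so does $\pi_1(\Sigma)$. In this case $\Sigma$ is
aspherical and $\pi_1$-injective, and we call it \emph{essential}. Otherwise
$H_3(X/A;\F_2)=0$, so $\widetilde\Sigma/A$ bounds a compact submanifold of $X/A$.
Thus one side $\widetilde D$ of $\widetilde\Sigma$ has compact quotient by $A$.
Call such a side \emph{shallow}.

Two shallow sides cannot cover $X$, because a group is never a finite union of
cosets of subgroups of infinite index. So any two of them are nested or disjoint.
In the tree dual to the hypersurfaces, a shallow side has finite depth, and only
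finitely many depths occur. Hence each shallow side lies in a maximal one. The
maximal ones are disjoint and are permuted by $\pi$. They project to disjoint
compact submanifolds $D_i\subset M$ with connected boundaries $\Sigma_i$. The
groups $\pi_1(D_i)$ and $\pi_1(\Sigma_i)$ have the same image $A_i$ in $\pi$, of
rank at most $2$.

Cut $M$ along the essential hypersurfaces outside the $D_i$. Each resulting
component $W$ is aspherical and $\pi_1$-injective, and has the form
\[
W=N\cup D_1\cup\dots\cup D_m,
\]
where $N$ is a single piece from Lemma~\ref{cut}. The map
$\pi_1(N)\to G=\pi_1(W)$ is onto. Let
$\widetilde N\subset\widetilde W\subset X$ be the corresponding $G$-covers.

It suffices to find, for each $W$, a block $N'$ and a homotopy equivalence
$W\to N'$ which is a diffeomorphism on the boundary. These maps then glue to a
homotopy equivalence from $M$ to a graph-manifold.

\head{Step 2} \textsl{The case where $G$ is VPC.}

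Choose a normal subgroup $\Z^k\subset G$ with $k\ge1$. If $W$ is closed, apply
Lemma~\ref{seifert} to an action of $G/\Z^k$ on $Y=\R^{4-k}$.

Otherwise $G$ has rank $3$. Then
$H_1(\widetilde W,\partial\widetilde W)\cong H^3(G;\Z G)\cong\Z$, so
$\partial\widetilde W$ has two components. Choose $\Z^k$ so that it preserves
both. Apply Lemma~\ref{seifert} to $Y=\R^{3-k}\times[-1,1]$, where an element
acts on the interval by $-1$ if it exchanges the two components, and trivially
otherwise. The resulting block has the same fundamental group and peripheral
structure as $W$, so the two are homotopy equivalent as pairs. A homotopy
equivalence of closed orientable aspherical $3$-manifolds is homotopic to a
diffeomorphism \cite[Chapter~2]{AFW}, which finishes this case.

\medskip
From now on $G$ is not VPC, so $N$ has a local $T^k$-action with $k=1$ or $2$. On
the universal cover of $N$ it becomes an action of $\R^k$, normalized by
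$\pi_1(N)$, in which the lattice $\Z^k$ acts by deck transformations. This gives
a homomorphism $\Z^k\to G$ with normal image.

\head{Step 3} \textsl{The homomorphism $\Z^k\to G$ is injective.}

Suppose that its kernel $\Lambda$ is nonzero. It is invariant under $\pi_1(N)$,
so it defines a local action of a subtorus on $N$. The fundamental group of each
orbit of this subtorus has finite, hence trivial, image in $G$. The orbit space
has dimension at most $3$. So $N$ has a cover of multiplicity at most $4$ by open
sets, each contained in a small tubular neighbourhood of an orbit.

The group $G$ acts freely on the nerve of the lifted cover of $\widetilde N$, and
this nerve has dimension at most $3$. The components of $\partial\widetilde N$
map into disjoint subcomplexes of it. It follows that $[N,\partial N]$ has zero
image in
\[
H_4\bigl(G,\pi_0(\partial\widetilde N);\F_2\bigr),\qquad
\pi_0(\partial\widetilde N)=\pi_0(\partial\widetilde W)\sqcup\bigsqcup_iG/A_i.
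\]
By excision, this image is also the image of
$[W,\partial W]\in H_4(G,\pi_0(\partial\widetilde W);\F_2)$. The latter class is
nonzero, since $W$ and its boundary are aspherical. Its image is nonzero as well,
since $H_4(A_i;\F_2)=0$. This is a contradiction.

\head{Step 4} \textsl{The base and its boundary.}

By Step~3, the kernel of $\pi_1(N)\to G$ acts trivially on $\Z^k$, so $\R^k$ acts
on $\widetilde N$. The action is proper, because $\Z^k$ acts properly and is
cocompact in $\R^k$. Its stabilizers are compact, so it is free. Thus
$\widetilde N=\R^k\times Y_0$, where $Y_0$ is an orientable manifold on which
$Q=G/\Z^k$ acts properly and cocompactly.

Fix $i$, and drop it from the notation. We have $\Z^k\subset A$ and
$\widetilde\Sigma=\R^k\times S$, where $S$ is a component of $\partial Y_0$. The
group $A/\Z^k$ acts properly and cocompactly on $S$, and $\pi_1(S)$ is VPC. If
$k=2$, then $S$ is a circle. If $k=1$ and $A$ has rank $2$, then $S$ has two ends
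and is a cylinder. If $k=1$ and $A\cong\Z$, then $S$ is a sphere or a torus.

Suppose that $S$ is a torus. We claim that $H_1(\widetilde D;\Z)\cong\Z$. Since
$X$ is contractible, the Mayer--Vietoris sequence shows that, for $j\ge1$, the
map $H_j(S)\to H_j(\widetilde D)$ is the projection onto a direct summand. Take a
map $D\to S^1$ inducing $\pi_1(D)\to A$. The preimage of a regular value lifts to
a compact $3$-manifold in $\widetilde D$, whose boundary is nonzero in
$H_2(\widetilde\Sigma)$. So $S$ is null-homologous in $\widetilde D$, and
$H_j(\widetilde D)=0$ for $j\ge2$.

If $H_1(\widetilde D)$ had rank $2$, every class in $H^1(S)$ would extend over
$\widetilde D$, and the cup product on $S$ would vanish. If $H_1(\widetilde D)$
were zero, $\widetilde D$ would be acyclic, and duality would give
\[
\Z^2\cong H_2(\widetilde D,\widetilde\Sigma)\cong H^2(D;\Z A)
\cong H^2(A;\Z A)=0.
\]
This proves the claim. The kernel of $H_1(S)\to H_1(\widetilde D)$ is therefore
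generated by a primitive class $\mu$, which is $A$-invariant up to sign.

\head{Step 5} \textsl{Filling the base.}

Give $S$ an invariant metric of constant curvature. We fill $S$ equivariantly by
a manifold $B$ as follows. A circle is filled by a disc, and a sphere by a ball.
A cylinder is filled by attaching a disc to each closed geodesic. A torus is
filled by attaching a disc to each closed geodesic of class $\pm\mu$. Doing this
over every $Q$-orbit of such components gives a manifold $Y\supset Y_0$ with a
proper cocompact action of $Q$.

By Lemma~\ref{seifert}, applied to $Y$ for existence and to $Y_0$ for uniqueness,
\[
N'=(\R^k\times Y)/G=N\cup D'_1\cup\dots\cup D'_m,\qquad
D'_i=(\R^k\times B_i)/A_i.
\]
This is a compact orientable $4$-manifold with $\partial N'=\partial W$, and each
$D_i'$ is aspherical.

We show that $\pi_1(\Sigma)\to\pi_1(D')$ factors through $\pi_1(D)$. If $B$ is
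contractible, then $\pi_1(D')=A$ and this is clear. If $B$ is a solid torus, then
$\pi_1(D')=\pi_1(\Sigma)/\langle\mu\rangle$. By Step~4 and the five lemma, this
group maps isomorphically onto the quotient of $\pi_1(D)$ by the commutator
subgroup of $\pi_1(\widetilde D)$, which gives the factorization.

So the identity of $N$ extends to a map $f:W\to N'$ taking each $D_i$ into
$D_i'$. It has degree one, so it is onto on fundamental groups. The covering
$\R^k\times Y\to N'$ defines a homomorphism $\pi_1(N')\to G$. Its composite with
$f_*$ is the identity, as one checks on $\pi_1(N)$. Hence $f_*$ is an
isomorphism, and $\R^k\times Y$ is the universal cover of $N'$. A map of degree
one is onto on homology with any local coefficients. As $\widetilde W$ is
contractible, so is $Y$. Thus $N'$ is a block, and $f$ is a homotopy equivalence
equal to the identity on the boundary.
\end{proof}

\begin{prop}\label{converse}
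Every orientable graph-manifold is homotopy equivalent to a graph-manifold with a
polarized $F$-structure, and hence to a manifold of zero minimal volume.
\end{prop}

\begin{proof}
The translations of $\R^k$ define a locally free local torus action on each
block. Let $\Sigma$ be a gluing hypersurface. It is modelled on $\R^3$, Nil or
Sol. Let $F$ be the nilradical of the model group, that is, $\R^3$, Nil or $\R^2$
respectively. A normal subgroup $\Z^k\subset\pi_1(\Sigma)$ spans a subgroup
$\R^k\subset F$, and so defines a \emph{standard} local torus action on $\Sigma$.

Two proper cocompact smooth actions of $\pi_1(\Sigma)/\Z^k$ on $\R^{3-k}$ are
conjugate, since $3-k\le2$. By Lemma~\ref{seifert}, the local action which an
adjacent block induces on $\Sigma$ is therefore conjugate to the standard one, by
a diffeomorphism homotopic to the identity. After changing the gluing map within
its homotopy class, we may assume that both induced actions are standard.

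On a collar of $\Sigma$, use the local action of the centre of $F$. In the flat
case it contains both induced actions. In the nil case it is contained in both,
and in the sol case it equals both. We obtain an $F$-structure whose local
actions are locally free and are nested on overlaps. It is polarized, so the
minimal volume vanishes by \cite{CG1}.
\end{proof}

\begin{proof}[Proof of the main theorem]
1) By the Margulis lemma of Kapovitch and Wilking \cite[Theorem~1]{KW}, there is
a universal $r\in(0,1)$ such that, if $\Ric\ge-3$, the fundamental group of every
ball of radius $r$ has finitely generated, virtually nilpotent image in $\pi$. By
Guth's theorem \cite{Gu}, there is a universal $\delta>0$ such that, if all balls
of radius $R$ have volume at most $\delta R^4$, then $M$ maps to a
$3$-dimensional simplicial complex with fibres of diameter at most $R$.

Take $R=r/3$ and $\varepsilon\le\delta R^4$. Pull back the open stars of a fine
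subdivision of the complex. This gives a cover of $M$ of multiplicity at most $4$
by sets of diameter less than $r$. These sets are polycyclic, and
Theorem~\ref{cover} applies.

2) If $|\sec|\le1$ and all unit balls have sufficiently small volume, then the
injectivity radius is everywhere small. So $M$ has an $F$-structure by
\cite{CG2}, and Theorem~\ref{Fthm} applies.
\end{proof}

\begin{cor}
For a closed orientable aspherical $4$-manifold $M$ the following are equivalent:
\begin{enumerate}
\item[(a)] $M$ is homotopy equivalent to a graph-manifold;
\item[(b)] $M$ is homotopy equivalent to a closed $4$-manifold of zero minimal
volume;
\item[(c)] $M$ is homotopy equivalent to a closed $4$-manifold of minimal volume
less than $\varepsilon$;
\item[(d)] $M$ is homotopy equivalent to a closed $4$-manifold with an
$F$-structure.
\end{enumerate}
\end{cor}

\begin{proof}
Proposition~\ref{converse} shows that (a) implies (b) and (d). Clearly (b)
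implies (c). By the main theorem, each of (c) and (d) implies (a).
\end{proof}

\end{document}
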